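\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\def\HH{{\mathbb H}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\T{{\mathcal T}}
\def\C{{\mathcal C}}

\begin{document}

\begin{center}
{\LARGE\bf Essential hyperbolic Coxeter polytopes\\[2pt] of finite volume.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\parbox{10.5cm}{\scriptsize
{\it Abstract.} A hyperbolic Coxeter polytope is called essential if its
reflection group is maximal and it cannot be cut into two Coxeter polytopes.
We prove that for $4\le n\le 11$ there are infinitely many essential Coxeter
$n$-polytopes of finite volume, and that the number of their commensurability
classes grows at least exponentially with the volume. For $n\ge5$ the groups
we obtain are not commensurable with any hybrid of arithmetic pieces.}
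\end{center}

\section*{Introduction}

A convex polytope $P$ in the hyperbolic space $\HH^n$ is called a {\it Coxeter
polytope} if its dihedral angles are integer submultiples of $\pi$. The
hyperplanes spanned by its facets are its {\it walls}. The reflections in the
walls generate a discrete group $\Gamma_P$ with fundamental chamber $P$. All
Coxeter polytopes below have finite volume.

Two operations produce new Coxeter polytopes from old ones. One can pass to a
chamber of a reflection subgroup of finite index, and one can sometimes glue
two polytopes along congruent facets. Following Felikson and
Tumarkin~\cite{FT}, we call $P$ {\it essential} if it arises in neither way,
that is, if
\begin{itemize}
\item[(a)] $\Gamma_P$ is not contained in a larger discrete reflection group;
\item[(b)] no hyperplane cuts $P$ into two Coxeter polytopes.
\end{itemize}
The classification of Coxeter polytopes reduces to that of the essential ones.
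Felikson and Tumarkin, who work with compact polytopes, conjectured that for
$n\ge4$ there are only finitely many of these. Such a statement would be a
counterpart of the finiteness theorem for maximal arithmetic reflection
groups~\cite{ABSW},~\cite{Nik}, which covers the non-compact case too.

Infinite series of Coxeter polytopes with $n\ge 4$ were found by
Makarov~\cite{Mak} and Allcock~\cite{All}. Infinitely many commensurability
classes were exhibited by Bogachev, Douba and Raimbault~\cite{BDR} (compact
polytopes, $n=4,5$) and by Guo, Ma, Zang and Zheng~\cite{GMZZ} (non-compact
polytopes, $n=4,5,6,7,9$). Each of these series is produced from finitely many
polytopes by the two operations above. The non-arithmetic polytopes of
Vinberg~\cite{V15} are also obtained by gluing.

In this paper we give a negative answer to the finiteness question for
polytopes of finite volume, in every dimension from 4 to 11. Our polytopes are
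non-compact, so the compact case of the conjecture is not addressed.

Each of them has an ideal vertex whose cross-section is the product of a
fixed simplex and a large plane triangle. The triangle carries a tiling by
squares and equilateral triangles, and over each tile we place standard
blocks. As in~\cite{Mak} and~\cite{V15}, blocks of different kinds meet along
right-angled facets. Here, however, these facets form a plane net, and no
hyperplane through the ideal vertex divides the result into two Coxeter
polytopes.

In Section~\ref{red} (Th.~\ref{min}) we show that any polytope of this shape
contains an essential polytope of the same shape. The blocks are described in
Section~\ref{blocks} and assembled in Section~\ref{exist} (Th.~\ref{ex}).
Section~\ref{count} contains the main result (Th.~\ref{main}). There we also
show (Th.~\ref{hyb}) that for $5\le n\le11$ our groups are not commensurable
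with lattices of the types constructed by Gromov and
Piatetski-Shapiro~\cite{GPS} and by Agol~\cite{Agol}. Fisher, Lafont, Miller
and Stover~\cite{FLMS} found sporadic reflection groups with this property and
proposed the problem of finding infinitely many commensurability classes.

\section{Polytopes over a tiling}\label{red}

Let $n=k+3$. We use the upper half-space model with boundary $\R^k\times\R^2$,
whose points are written $(x;y)$. A hyperplane is either {\it vertical} or a
hemisphere. A {\it mirror} of a group is the fixed hyperplane of one of its
reflections.

In each dimension we fix a root lattice $X\subset\R^k$, with roots of squared
length 2. The full group of isometries of the set $X$ is generated by
reflections. We denote by $\Delta$ a fundamental simplex of this group with a
vertex at $0$.
$$
\begin{array}{|c|cccccccc|}\hline
n&4&5&6&7&8&9&10&11\\ \hline
X&A_1&D_2&D_3&D_4&D_5&D_6&E_7&E_8\\
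\Delta&\widetilde A_1&\widetilde C_2&\widetilde B_3&\widetilde F_4&
\widetilde B_5&\widetilde B_6&\widetilde E_7&\widetilde E_8\\
\max_\Delta|x|^2&1/2&1&1&1&5/4&3/2&3/2&1\\ \hline
\end{array}
$$
For $X=D_k$, $k\ne4$, the simplex is given by $x_1\ge\dots\ge x_k\ge0$,
$x_1+x_2\le1$.

Let $\T$ be an edge-to-edge tiling of $\R^2$ by squares and equilateral
triangles of side 2, and let $V$ be its set of vertices. Distinct vertices are
at distance at least 2. Let $\Pi$ be a triangle with angles
$\frac\pi2,\frac\pi3,\frac\pi6$, and let $G$ be the group generated by the
reflections in its sides. We call $(\T,\Pi)$ {\it admissible} if
\begin{itemize}
\item[(T1)] $G$ preserves $\T$ and contains every reflection preserving $V$;
\item[(T2)] the vertex of the right angle of $\Pi$ is the centre of a square
of $\T$ whose sides are parallel to the legs of $\Pi$.
\end{itemize}
Since $G$ contains a rotation of order 6, such a tiling has tiles of both
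kinds and oriented edges in twelve equally spaced directions.

For $y\in V$ let $s_y$ be the hemisphere of radius $\sqrt2$ with centre
$(0;y)$. Given an admissible pair, denote by $\C=\C_n(\T,\Pi)$ the set of all
Coxeter $n$-polytopes $P$ such that
\begin{itemize}
\item the vertical walls of $P$ are exactly the walls of $\Delta\times\Pi$;
\item $s_y$ is a wall of $P$ for every $y\in V\cap\Pi$.
\end{itemize}

The first lemma is a version of Shimizu's inequality.

\begin{lemma}\label{rad}
Let $\Gamma$ be a discrete reflection group of finite covolume containing the
translations by $X$. Then every hemispherical mirror of $\Gamma$ has radius at
most $\sqrt2$. The centres of two mirrors of radius $\sqrt2$ are at distance
either $\sqrt2$ or at least $2$.
\end{lemma}

\begin{proof}
Since $\infty$ is a cusp of $\Gamma$, there is a largest radius $r$ of a
mirror. Take two mirrors of radius $r$ with centres at distance $d\ne r$. The
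image of one under the reflection in the other has radius $r^3/|d^2-r^2|$.
This is at most $r$, so $d\ge\sqrt2\,r$. Thus, either $d=r$ or
$d\ge\sqrt2\,r$. A translation by a root gives a pair with $d=\sqrt2$, whence
$r\le\sqrt2$.
\end{proof}

\noindent{\bf Remark.} Suppose in addition that a chamber of $\Gamma$ has the
same vertical walls as $\Delta\times\Pi$. By the lemma, the top point of $s_y$
lies strictly above all hemispherical mirrors other than $s_y$. Hence, if
$y\in\Pi$ and $s_y$ is a mirror, then $s_y$ is a wall of this chamber.

\begin{lemma}\label{over}
Let $P\in\C$, and let $\Gamma$ be a discrete reflection group containing
$\Gamma_P$. Then $P$ contains a chamber of $\Gamma$ that belongs to $\C$.
\end{lemma}

\begin{proof}
By the remark, it is enough to show that every vertical mirror $H$ of $\Gamma$
is a mirror of $\Gamma_P$. Let $H$ have equation $(u,x)+(w,y)=c$, where
$|u|^2+|w|^2=1$. Let $Z$ be the set of centres of the mirrors of $\Gamma$ of
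radius $\sqrt2$. This set contains $X\times V$ and is symmetric in $H$. By
Lemma~\ref{rad}, a point of $Z$ at distance less than $1/\sqrt2$ from $H$ lies
on $H$.

Suppose that $u\ne0$ and $w\ne0$. Choose a root $\alpha\in X$ with
$(u,\alpha)\ne0$. Since $|(u,\alpha)|<\sqrt2$, for each $y\in V$ one of the
points $(j\alpha;y)$, $j\in\Z$, is at distance less than $1/\sqrt2$ from $H$.
Therefore, $(w,y)-c\in(u,\alpha)\Z$ for all $y\in V$. But the edge vectors of
$\T$ generate a dense subgroup of the plane. This forces $w=0$, a
contradiction.

Suppose that $w=0$, and fix $y\in V$. Every point of $\R^k$ is at distance
less than $\sqrt2$ from $X$, so $Z\cap(\R^k\times\{y\})=X\times\{y\}$. Hence,
the reflection in $H$ preserves $X$ and belongs to $\Gamma_P$.

Suppose that $u=0$. Then the reflection preserves
$Z_0=\{y\mid(0;y)\in Z\}$. A point of $Z_0\setminus V$ is at distance at least
$\sqrt2$ from $V$, so it is the centre of a square. Join two points of $Z_0$
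if they are at distance 2. The centre of a square is not joined to $V$,
because each point at distance 2 from it is within $\sqrt2$ of a corner of the
square. Two centres are joined only if the squares have a common side. Thus,
$V$ is a connected component of our graph, and it is the only one containing a
triangle. So the reflection preserves $V$, and it belongs to $G$ by (T1).
\end{proof}

\begin{lemma}\label{cut}
If a hyperplane $H$ cuts $P\in\C$ into two Coxeter polytopes, then one of them
belongs to $\C$.
\end{lemma}

\begin{proof}
Let $H$ be a hemisphere. The part of $P$ above $H$ has the same vertical walls
as $P$. By Lemma~\ref{rad} applied to this part, the radius of $H$ is at most
$\sqrt2$. So the top points of the walls $s_y$ lie above $H$, and this part
belongs to $\C$.

It remains to exclude a vertical hyperplane $(u,x)+(w,y)=c$. If $H$ meets the
relative interior of a facet of $P$, then it is orthogonal to this facet, since
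neither of the two supplementary angles is obtuse. We claim that
$$
\parbox{10.5cm}{if $y\in V\cap\Pi$, and $H$ contains an interior point of
$\Delta\times\Pi$ at distance less than 1 from $(0;y)$, then $H$ contains
$(0;y)$.}\leqno{(*)}
$$
Indeed, let $t<1$ be this distance. Consider another wall of radius
$r\le\sqrt2$, with centre at distance $d$ from $(0;y)$. Then $d^2\ge2+r^2$,
and
$$
\bigl((d-t)^2-r^2\bigr)-(t^2-2)>(d-1)^2+1-r^2\ge4-2\sqrt{2+r^2}\ge0 .
$$
So over our point the wall $s_y$ is higher than all the others. Hence, $H$ is
orthogonal to $s_y$, which proves ($*$).

Suppose that $w\ne0$. There are two sides $\ell_1,\ell_2$ of $\Pi$ such that
the facets $\Delta\times\ell_i$ are not orthogonal to $H$, and so are not cut
by $H$. Their convex hull is $\Delta\times\Pi$, so they lie on opposite sides
of $H$. Thus, $H$ contains their intersection, and $u=0$. Now $H$ is given by
a line through a vertex of $\Pi$ that cuts the opposite side, necessarily at a
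right angle. This is the altitude from the right angle. By (T2), there is a
point of $V\cap\Pi$ with coordinates $(1,1)$ along the legs. The altitude
misses this point and passes at distance less than 1 from it, contrary to
($*$).

Suppose that $w=0$, so that $H$ cuts $\Delta$. For $k=1$ this contradicts
($*$) at once. Let $k\ge2$. As before, $H$ contains the intersection of two
facets of $\Delta$ and is orthogonal to all the other facets. The two
corresponding nodes of the diagram of $\Delta$ then have the same neighbours
among the other nodes. The diagram is a tree, so they are leaves attached to
one node. This leaves two cases. In the first, $X=D_k$ with $k\ne4$, and $H$
is the hyperplane $x_1=\frac12$, which contradicts ($*$). In the second,
$X=D_3$ and one of the two facets is $x_3=0$. Then $H$ divides a right angle
into $\arctan\sqrt2$ and its complement, and these are not submultiples of
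$\pi$.
\end{proof}

If $P\in\C$ is not essential, then Lemma~\ref{over} or Lemma~\ref{cut} gives a
smaller polytope of $\C$ inside $P$. The volume drops at least by the volume
of some Coxeter polytope. These volumes are bounded away from zero by the
Kazhdan--Margulis theorem, so the process stops. We arrive at the following

\begin{theorem}\label{min}
Every polytope of $\C$ contains an essential polytope belonging to $\C$.
\end{theorem}

\section{Blocks}\label{blocks}

We recall that two nodes of a Coxeter diagram are joined with weight
$\cos\frac\pi j$ if the walls meet at the angle $\frac\pi j$ (label $j$), with
weight 1 if they are parallel (label $\infty$), and with weight greater than 1
if they diverge (dotted edge). Suppose that the centre of a hemisphere of
radius $r$ is at distance $d$ from a vertical wall, or from the centre of a
hemisphere of radius $r'$. Then the weight equals respectively
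\begin{equation}\label{w}
\frac dr\qquad\text{or}\qquad\frac{d^2-r^2-r'^2}{2rr'} .
\end{equation}
A minimal non-elliptic subdiagram is either connected parabolic or a Lann\'er
diagram; dotted edges count as Lann\'er diagrams. Both kinds are listed
in~\cite{V85}. We need the following form of Vinberg's finite volume
criterion~\cite{V72}.

\begin{lemma}\label{crit}
Consider an acute-angled polyhedron in $\HH^n$ with connected diagram, whose
outer normals $e_i$ span $\R^{n,1}$. Its volume is finite provided that
\begin{itemize}
\item[\rm(i)] every connected parabolic subdiagram is a component of a
parabolic subdiagram of rank $n-1$;
\item[\rm(ii)] for every Lann\'er subdiagram $S$, either $n+1-|S|$ other nodes
are not joined to $S$, or some node of $S$ corresponds to a facet of finite
volume.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K=\{v\mid(v,e_i)\le0\text{ for all }i\}$. By Vinberg's criterion, the
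volume is finite if (i) holds and no non-zero $v\in K$ is orthogonal to all
the vectors of a Lann\'er subdiagram $S$. Suppose that such a $v$ exists. The
space $S^\perp$ is positive definite, so $(v,v)>0$. This is impossible if $v$
lies in the cone over a facet of finite volume. In the other case, the vectors
$e_j$ not joined to $S$ form a basis of $S^\perp$. The inverse of their Gram
matrix is non-negative, so $v=-\sum c_je_j$ with $c_j\ge0$. For any $e_i$
outside the support of this sum we get $(v,e_i)\ge0$, hence $(v,e_i)=0$. So
the support is not joined to the rest of the diagram, a contradiction.
\end{proof}

The barycentric subdivisions of a square and of a triangle of side 2 consist
of copies of the triangles
$$
\tau_4:\ (0,0),(1,0),(1,1)\qquad\text{and}\qquad
\tau_3:\ (0,0),(1,0),(1,t),\quad t=1/\sqrt3 .
$$
In both of them we denote the side $y_2=0$ by $h$, the side $y_1=1$ by $m$,
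and the hypotenuse by $g$. Thus, $h$ is half of an edge of the tile.

Let $X=E_8$ or $D_6$. Denote the walls of $\Delta$ by $a_0,\dots,a_k$, and the
vertex opposite to $a_i$ by $p_i$, with $p_0=0$.

For $E_8$ the nodes $a_0,\dots,a_7$ form a chain, and $a_8$ is attached to
$a_5$. The squared distances from $p_0,p_1,p_7,p_8$ to the opposite walls are
$\frac12,\frac18,\frac18,\frac1{18}$, and
$$
|p_1|^2=\tfrac12,\quad |p_7|^2=1,\quad |p_8|^2=\tfrac89,
$$
$$
|p_1-p_7|^2=\tfrac12,\quad |p_1-p_8|^2=\tfrac7{18},\quad
|p_7-p_8|^2=\tfrac29 .
$$

For $D_6$ the wall $a_0$ is $x_1+x_2=1$, the wall $a_i$ is $x_i=x_{i+1}$ for
$1\le i\le5$, and $a_6$ is $x_6=0$. So $a_1,\dots,a_6$ form a chain whose last
edge has label 4, and $a_0$ is attached to $a_2$. We have $p_1=(1,0,\dots,0)$.
For $j\ge2$ the first $j$ coordinates of $p_j$ equal $\frac12$, and the others
vanish. We also put $q=\frac13(2,1,1,1,1,0)$.

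The {\it block} $B(X,\tau)$ is the part of the upper half-space over
$\Delta\times\tau$ lying above the hemisphere $s=s_{(0,0)}$ and above the
hemispheres $b_i$ of Table~\ref{sph}.

\begin{table}[htb]
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|lc|lc|lc|lc|}\hline
&\multicolumn{2}{c|}{B(E_8,\tau_4)}&\multicolumn{2}{c|}{B(E_8,\tau_3)}&
\multicolumn{2}{c|}{B(D_6,\tau_4)}&\multicolumn{2}{c|}{B(D_6,\tau_3)}\\ \hline
b_1&(p_1;1,1)&\frac12&(p_8;1,t)&\frac29&(p_6;1,0)&\frac12&(p_6;1,0)&\frac12\\
b_2&(p_7;1,\frac12)&\frac14&(p_7;1,\frac t2)&\frac1{12}&(p_6;1,1)&\frac12&
(q;1,t)&\frac29\\
b_3&(p_8;\frac56,\frac23)&\frac1{36}&&&(p_1;1,1)&1&(p_1;1,t)&\frac13\\
b_4&&&&&(p_4;1,\frac12)&\frac14&(p_4;1,\frac t2)&\frac1{12}\\
b_5&&&&&(p_5;\frac34,\frac12)&\frac1{16}&(p_3;1,t)&\frac1{12}\\ \hline
\end{array}
$$
\caption{Centres and squared radii.}\label{sph}
\end{table}

\begin{lemma}\label{bl}
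The four blocks are Coxeter polytopes of finite volume.
\end{lemma}

\begin{proof}
The diagrams are computed from~(\ref{w}). For each block we list all the edges
except those of the diagram of $\Delta$, and a symmetry of the diagram.

Next we list, up to this symmetry, parabolic subdiagrams of rank $n-1$, with
components separated by bars. Every connected parabolic subdiagram occurs
among these components or their symmetric images. Here $a_{i..j}$ stands for
$a_i,a_{i+1},\dots,a_j$.

Finally we list, up to the symmetry, the Lann\'er subdiagrams, each followed
in brackets by the nodes not joined to it. There is no label 5, and the edges
with finite labels form no cycle of length less than 6. So a Lann\'er
subdiagram is either a dotted edge or a path on three nodes containing a
label 6.

\medskip\noindent{\it The block $B(E_8,\tau_4)$.}
\begin{itemize}\itemsep0pt
\item[] Label 3: $sa_0$, $b_1a_1$.\quad
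Label 4: $sm$, $mg$, $gh$, $b_2a_7$, $b_2g$, $b_3g$.
\item[] Label $\infty$: $b_2h$, $b_3m$.\quad Dotted: $b_1h$, $b_3a_8$, $b_3h$.
\item[] Symmetry: $(a_0a_6)(a_1a_5)(a_2a_4)(sa_7)(b_1a_8)(mb_2)(hb_3)$.
\item[] Parabolic: $a_{0..8}|hgm$;\ \ $b_1a_{1..8}|smg$;\ \
$b_1a_{0..6}a_8|mgb_2$;\\
$msa_{0..2}b_1|a_{4..8}b_2$;\ \ $msa_{0..6}a_8|b_2h$;\ \ $msa_{0..7}b_2$.
\item[] Lann\'er: $b_1h\ [msa_0a_{2..8}]$;\ \ $b_3h\ [sa_{0..7}]$.
\end{itemize}

\noindent{\it The block $B(E_8,\tau_3)$.}
\begin{itemize}\itemsep0pt
\item[] Label 3: $sa_0$, $b_1a_8$, $mg$.\quad Label 4: $sm$.\quad
Label 6: $gh$, $b_2g$.
\item[] Label $\infty$: $b_2h$.\quad Dotted: $b_1h$, $b_2a_7$.
\item[] Symmetry: $(a_6a_8)(a_7b_1)(hb_2)$.
\item[] Parabolic: $a_{0..8}|hgm$;\ \ $a_{3..8}b_1|a_1a_0smg$;\ \
$msa_{0..6}a_8|b_2h$.
\item[] Lann\'er: $b_1h\ [msa_{0..7}]$.
\end{itemize}

\noindent{\it The block $B(D_6,\tau_4)$.}
\begin{itemize}\itemsep0pt
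\item[] Label 3: $sa_0$, $sb_2$.
\item[] Label 4: $sm$, $mg$, $gh$, $b_1a_6$, $b_2a_6$, $b_3a_1$, $b_1b_3$,
$b_4a_4$, $b_4g$, $b_5g$.
\item[] Label $\infty$: $b_1g$, $b_3h$, $b_4h$, $b_5m$, $b_3b_5$.\quad
Dotted: $b_2h$, $b_5a_5$, $b_5h$.
\item[] Symmetry: $(a_0a_3)(sa_4)(b_2a_5)(mb_4)(hb_5)$.
\item[] Parabolic: $a_{0..6}|hgm$;\ \ $b_3a_{1..6}|smg$;\ \
$b_2sa_{0..5}|b_1g$;\\
$msa_0a_{2..6}|b_3h$;\ \ $msa_0a_{2..4}b_4|a_6b_1b_3$;\ \
$b_3a_{1..4}b_4|msb_2a_6$;\\
$a_{0..3}b_3|a_5a_6b_2|mgb_4$;\ \ $msa_{0..3}|a_5a_6b_1|b_4h$;\ \
$msa_0b_2|a_{3..5}b_4|a_1b_3b_1$.
\item[] Lann\'er: $b_2h\ [ma_{0..5}b_1]$;\ \ $b_5h\ [sa_{0..4}a_6b_1]$.
\end{itemize}

\noindent{\it The block $B(D_6,\tau_3)$.}
\begin{itemize}\itemsep0pt
\item[] Label 3: $sa_0$, $b_2a_1$, $b_2a_5$, $mg$.\quad
Label 4: $sm$, $b_1a_6$, $b_1g$.
\item[] Label 6: $gh$, $b_4g$.\quad
Label $\infty$: $b_3h$, $b_4h$, $b_3b_5$, $b_4b_5$.
\item[] Dotted: $b_2h$, $b_4a_4$, $b_3a_1$, $b_5a_3$, $b_1b_3$, $b_1b_5$,
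$b_3b_4$, $b_5h$.
\item[] Symmetry: $(a_1a_3)(a_4b_2)(hb_4)(b_3b_5)$.
\item[] Parabolic: $a_{0..6}|hgm$;\ \ $a_{1..5}b_2|smgb_1$;\ \
$sa_{0..4}b_2|a_6b_1g$;\\
$msa_0a_{2..6}|b_3h$;\ \ $msa_{0..3}|a_5a_6b_1|b_4h$;\ \
$a_2a_0smg|a_{4..6}b_2|b_3b_5$.
\item[] Lann\'er: $b_2h\ [msa_0a_{2..4}a_6b_1]$;\ \
$b_3a_1\ [gmsa_0a_{3..6}]$;\\
$b_1b_3\ [msa_0a_{2..5}b_2]$;\ \ $b_5h\ [msa_{0..2}a_{4..6}]$;\ \
$b_1gh\ [sa_{0..5}]$.
\end{itemize}

The brackets contain $n+1-|S|$ nodes in every case but one, namely $S=b_3h$ in
the first block. There the facet $h$ has finite volume: on
$\Delta\times[0,1]$ we have $|x|^2+y_1^2\le2$, so the ball bounded by $s$
covers this set. Thus, Lemma~\ref{crit} applies to all four blocks.
\end{proof}

\section{Construction of polytopes}\label{exist}

Fix an admissible pair $(\T,\Pi)$. We construct a polytope of
$\C_n(\T,\Pi)$ in each dimension.

\subsection{Dimensions 9 and 11}

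By {\it cells} we mean the triangles of the barycentric subdivision of $\T$.
Since $G$ preserves $\T$, the triangle $\Pi$ is a union of cells. Over each of
them place a copy of $B(X,\tau_4)$ or $B(X,\tau_3)$, moved by the isometry of
$\R^2$ that takes $\tau_4$ or $\tau_3$ to the cell and respects the names of
the sides. Let $P_n$ be the union of these copies.

\begin{lemma}\label{glue}
For $n=9$ and $n=11$ we have $P_n\in\C_n(\T,\Pi)$.
\end{lemma}

\begin{proof}
Blocks over adjacent cells of the same shape are mirror images of each other.
Cells of different shapes can share only the side $h$. By the lists in
Lemma~\ref{bl}, the only hemispheres crossing $h$ are $s$ and, for $X=D_6$,
also $b_1$. They are orthogonal to $h$ and are the same in both blocks. Hence,
adjacent blocks always meet in a common facet.

Denote by $z$ a point of $\Delta\times\Pi$, and by $\eta$ the height. The
exterior of a hemisphere with centre $c$ and radius $r$ is given by
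$|z|^2+\eta^2\ge2(c,z)-|c|^2+r^2$. So $P_n$ is given by
$|z|^2+\eta^2\ge\psi(z)$, where $\psi$ is continuous, piecewise affine, and
convex over each cell. The centres of the hemispheres of a block lie in
$\Delta\times\tau$. Therefore, $\psi$ does not decrease when we move
orthogonally from a common side of two cells into either of them. It follows
that $\psi$ is convex. Thus, it is the maximum of its affine pieces, and $P_n$
is a convex polytope of finite volume.

A dihedral angle of $P_n$ is an angle of $\Delta\times\Pi$, or an angle of a
block, or twice the angle between a hemisphere of a block and one of the walls
$g,m$. In the last case the angle in the block is $\frac\pi4$ or $\frac\pi6$.
So $P_n$ is a Coxeter polytope, and it has the required walls.
\end{proof}

\subsection{Dimensions 4--7}

By a theorem of Borcherds~\cite[Example 5.6]{Bor} (see also
\cite[Th.~2.2]{All}), a face of a Coxeter polytope is itself a Coxeter polytope
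if its elliptic diagram has no component of type $A_l$ or $D_5$. We take the
following faces.
$$
\begin{array}{|c|c|c|c|c|}\hline
n&\text{polytope}&\text{walls}&\text{type}&X\\ \hline
4&P_{11}&a_2,\dots,a_8&E_7&A_1\\
5&P_9&a_3,\dots,a_6&B_4&D_2\\
6&P_9&a_4,a_5,a_6&B_3&D_3\\
7&P_{11}&a_4,a_5,a_6,a_8&D_4&D_4\\ \hline
\end{array}
$$
In each case the chosen walls intersect the lattice $E_8$ or $D_6$ in the
lattice $X$ shown, and the simplex in the simplex of $X$. For $n=7$ note that
the roots of $a_3$ and $a_7$ project to unit vectors with inner product
$-\frac12$, so that $a_0,a_1,a_2,a_3,a_7$ cut out the simplex
$\widetilde F_4$. The face contains the top points of the hemispheres $s_y$,
$y\in V\cap\Pi$. Hence, it belongs to $\C_n(\T,\Pi)$.

\subsection{Dimensions 8 and 10}

We use the theorem of Brink~\cite{Br} (see also~\cite{All2}). Keep only the
edges with odd labels in a Coxeter diagram, and suppose that the component of
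a node is a tree. Then the centralizer of the corresponding reflection is
generated by reflections.

For the wall $a_6$ of $P_9$ this component is a single node. For the wall
$a_1$ of $P_{11}$ it consists of $a_0,\dots,a_8$ and of the copies of $s$ and
$b_1$. By the description of the angles in Lemma~\ref{glue}, each of these
copies is a leaf attached to $a_0$, $a_1$ or $a_8$. So in both cases we have a
tree.

Let $H$ be the wall in question. Its stabilizer acts on $H$ as the group
generated by the reflections in the mirrors orthogonal to $H$. Furthermore,
$H$ is tiled by images of facets of the polytope, and any two images of one
facet are equivalent under the stabilizer. So the covolume of this group does
not exceed the total volume of the facets. Its vertical mirrors are those of
$\Delta\times\Pi$ for $X=D_5$ and $X=E_7$ respectively, and all the $s_y$ are
among its mirrors. By the remark to Lemma~\ref{rad}, one of its chambers
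belongs to $\C_8(\T,\Pi)$ or $\C_{10}(\T,\Pi)$ respectively.

\medskip

Every face used above is a union of faces of blocks, and the number of blocks
is at most a constant times the area of $\Pi$. This gives the following

\begin{theorem}\label{ex}
There is a constant $C$ such that for $4\le n\le11$ and for every admissible
pair $(\T,\Pi)$ the set $\C_n(\T,\Pi)$ contains a polytope of volume at most
$C\cdot{\rm area}(\Pi)$.
\end{theorem}

\section{Essential polytopes}\label{count}

Take the Archimedean tiling $3.4.6.4$ with side 2, and cut each hexagon into
six triangles. Denote the result by $\T_0$, and its set of vertices by $V_0$.
The centres of the hexagons form a hexagonal lattice $\Lambda$ with minimal
distance $2+2\sqrt3$; we place the origin $O$ at one of them. The points of
$\Lambda$ have six neighbours at distance 2 in $V_0$, and the other vertices
have five. The tiling $\T_0$ has the same symmetries as $\Lambda$.

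Let $N$ be a large odd integer. Let $\Pi$ be the $N$-fold dilation of a
fundamental triangle of $\T_0$ with vertex $O$, and let $L$ be the diameter of
$\Pi$. The sides of $\Pi$ lie on mirrors of $\T_0$. Condition (T2) holds
because $N$ is odd.

A hexagon together with the six squares and six triangles around it forms a
regular dodecagon. Its contents can be rotated through $\frac\pi6$ without
disturbing the other tiles. This move is standard in the study of
square-triangle tilings (see~\cite{OH}). The dodecagons centred at the points
of $2\Lambda$ are disjoint. Consider those of them that lie in the interior of
$\Pi$, at distance more than $L/\sqrt3+100$ from $O$. Their number $M$ is at
least $\varepsilon N^2$ for some constant $\varepsilon>0$.

For a non-empty set $J$ of these dodecagons, rotate the members of $J$ and all
their images under $G$. We obtain a $G$-invariant tiling $\T_J$ with a set of
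vertices $V_J\ne V_0$. Different sets $J$ give different sets $V_J\cap\Pi$.

\begin{lemma}\label{til}
The pair $(\T_J,\Pi)$ is admissible.
\end{lemma}

\begin{proof}
Only (T1) needs a proof. Suppose that the reflections preserving $V_J$
generate a group $G'\ne G$. This is a crystallographic reflection group
containing $G$, so it is of type $\widetilde G_2$ too. A proper hexagonal
sublattice of a hexagonal lattice has index at least 3. Hence, the chamber
$\Pi'\subset\Pi$ of $G'$ with vertex $O$ has diameter at most $L/\sqrt3$.

The sets $V_J$ and $V_0$ coincide within distance $L/\sqrt3+100$ from $O$. So
the reflection in any side of $\Pi'$ preserves the part of $V_0$ in a disc of
radius 100 centred on this side. Counting neighbours, we see that it takes
some three mutually nearest points of $\Lambda$ into $\Lambda$. Therefore, it
preserves $\Lambda$ and $V_0$. Now $V_J$ and $V_0$ are both $G'$-invariant and
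coincide on $\Pi'$. Thus, $V_J=V_0$, a contradiction.
\end{proof}

By Theorems~\ref{min} and~\ref{ex}, there is an essential polytope
$Q_J\in\C_n(\T_J,\Pi)$ of volume $O(N^2)$. Below, commensurability is
understood up to conjugation.

\begin{theorem}\label{main}
Let $4\le n\le11$. There is a constant $c>1$ such that for all sufficiently
large $v$ there exist at least $c^v$ essential Coxeter polytopes in $\HH^n$ of
volume at most $v$ whose groups are pairwise incommensurable and not
quasi-arithmetic. In particular, no finite set of polytopes yields all Coxeter
$n$-polytopes of finite volume by gluing and by passing to reflection
subgroups of finite index.
\end{theorem}

\begin{proof}
The set $V_J\cap\Pi$ contains $O$ and a vertex $y$ with $|y|^2=8+4\sqrt3$,
namely a vertex of the dodecagon centred at $O$. By~(\ref{w}), the walls $s_O$
and $s_y$ are joined with weight $1+\sqrt3$. Its square is an irrational
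cyclic product of the Gram matrix. For a non-compact quasi-arithmetic Coxeter
polytope all cyclic products are rational~\cite{V67}. Hence, $\Gamma_{Q_J}$ is
not quasi-arithmetic, and in particular not arithmetic.

By the theorem of Margulis~\cite{Mar}, the commensurator of a non-arithmetic
lattice is discrete. By condition (a), $\Gamma_{Q_J}$ is then the group
generated by all reflections of its commensurator. So two of our polytopes
with commensurable groups are isometric.

The centre of a hemispherical wall of $Q_J$ lies in $\Delta\times\Pi$, and the
centres of two walls of radius $\sqrt2$ are at distance at least 2. On the
other hand, every point of $\Delta\times\Pi$ is within $\sqrt{3/2+2}<2$ of a
point $(0;y)$ with $y\in V_J\cap\Pi$. Thus, the $s_y$ are the only walls of
radius $\sqrt2$. An isometry $Q_J\to Q_{J'}$ fixing $\infty$ induces a
Euclidean isometry of $\Delta\times\Pi$. For large $N$ it preserves the two
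factors, and it is trivial on the scalene triangle $\Pi$. Hence, $J=J'$.

By the Margulis lemma, the number of ideal vertices of $Q_J$ is at most a
constant times its volume. So each isometry class contains $O(N^2)$ of the
$2^M-1$ polytopes $Q_J$. Since $M\ge\varepsilon N^2$ and the volumes are
$O(N^2)$, it remains to take the largest odd $N$ for which the volume bound
does not exceed $v$.
\end{proof}

Call a hyperbolic manifold of finite volume a {\it hybrid} if finitely many
disjoint properly embedded totally geodesic hypersurfaces cut it into pieces
whose fundamental groups are contained in arithmetic lattices. The manifolds
of~\cite{GPS} and~\cite{Agol} and their analogues in all dimensions are
hybrids, and so is any finite cover of a hybrid.

\begin{theorem}\label{hyb}
For $5\le n\le11$ the groups $\Gamma_{Q_J}$ are not commensurable with the
fundamental group of any hybrid.
\end{theorem}

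\begin{proof}
Suppose that $\HH^n/\Gamma$ is a hybrid for a subgroup $\Gamma$ of finite
index in $\Gamma_{Q_J}$. The translations of $\Gamma$ at $\infty$ form a
lattice $T$ of finite index in $X\oplus N\Lambda$. The cutting hypersurfaces
lift to a locally finite $T$-invariant family of disjoint hyperplanes. The
hemispheres of this family have bounded radii, since each is disjoint from its
translates. The vertical hyperplanes of the family are parallel. Hence, some
complementary region is invariant under a sublattice $T'\subset T$ of corank
at most 1, and $T'$ lies in an arithmetic lattice.

This lattice is not cocompact, so it is commensurable with the group of units
of a rational quadratic form. Therefore, the squared lengths of non-zero
vectors of $T'$ have rational ratios. But $X$ and $N\Lambda$ both have rank at
least 2, so $T'$ contains non-zero vectors of both. The squared lengths lie in
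$\Q$ for $X$ and in $(2+\sqrt3)\Q$ for $N\Lambda$, a contradiction.
\end{proof}

\end{document}
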